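\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{NaC}{Notation and Convention}

\newcommand{\bs}{\boldsymbol}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\fC}{\mathfrak C}\newcommand{\fE}{\mathfrak E}\newcommand{\fN}{\mathfrak N}
\newcommand{\bfT}{\mathbf T}
\newcommand{\HBM}{H^{\mathrm{BM}}}
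\newcommand{\vir}{\mathrm{vir}}\newcommand{\DT}{\mathrm{DT4}}
\newcommand{\sHom}{\mathcal{H}om}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\FS}{FS}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vdim}{vdim}\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\title{DT4 virtual classes via vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kinjo recovered the virtual class of a quasi-smooth derived scheme with a global resolution from the perverse sheaf of vanishing cycles on its $-1$-shifted cotangent space. He conjectured that, for a $-2$-shifted symplectic derived scheme, taking vanishing cycles a second time gives the DT4 virtual class. We prove this conjecture. The proof covers both virtual classes, for arbitrary derived Artin stacks, with integer coefficients and with no global resolution. It also determines the iterated vanishing cycle sheaf: this sheaf is the inverse Fourier--Sato transform of the original one, and its support is exactly the intrinsic normal cone.
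\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History}

A quasi-smooth derived scheme $\bs Y$ of virtual dimension $d$ has a virtual fundamental class, built from the intrinsic normal cone of its truncation $Y$ \cite{BF97,LT98}. It also gives rise to a perverse sheaf. Indeed, $\bfT^*[-1]\bs Y$ is $-1$-shifted symplectic \cite{PTVV13} and canonically oriented, so its truncation $\widetilde Y$ carries the sheaf of vanishing cycles
\[
\cP_{\bs Y}\coloneqq\varphi_{\bfT^*[-1]\bs Y}
\]
of \cite{BBDJS15}. Globalizing a theorem of Davison \cite{Dav17}, Kinjo \cite{Kin22} showed that the two direct images of $\cP_{\bs Y}$ along $\pi\colon\widetilde Y\to Y$ are shifts of the constant sheaf and of the dualizing complex. The map $\pi_!\cP_{\bs Y}\to\pi_*\cP_{\bs Y}$ thus defines a Borel--Moore class $e_\varphi(\bfT^*[-1]\bs Y)$. The main theorem of \cite{Kin25} identifies this class, rationally and up to the sign $(-1)^{d(d-1)/2}$, with the virtual fundamental class, provided that the cotangent complex has a global resolution.

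Moduli spaces of sheaves on Calabi--Yau fourfolds are $-2$-shifted symplectic and usually not quasi-smooth. Their DT4 virtual classes were constructed in special cases by Cao--Leung \cite{CL14}, and then by Borisov--Joyce \cite{BJ17} and Oh--Thomas \cite{OT23}. For such a $\bs Y$, the symplectic form is a quadratic function $q$ on the stack $\widetilde Y$. Kinjo conjectured that his theorem extends to this setting when one uses the iterated vanishing cycle sheaf $\varphi_q(\cP_{\bs Y})$ \cite[Conjectures 6.1 and 6.4]{Kin25}. He checked this, up to sign, when $Y$ is smooth and the cotangent complex has a resolution with zero differentials.

\subsection{Results}

Let $\bs Y$ be a derived Artin stack, possibly higher, locally of finite presentation over $\bC$ and of virtual dimension $d$. The sheaf $\cP_{\bs Y}$ is defined in this generality \cite{BBBBJ15,KKPS25}, and we take it with coefficients in $\bZ$. Let $0\colon Y\to\widetilde Y$ be the zero section.

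\begin{thm}\label{thm:main}
The following statements hold, compatibly with \'etale pullback in $\bs Y$.
\begin{itemize}
\item[(i)] There are isomorphisms
\[
\gamma\colon 0^!\cP_{\bs Y}\cong\bZ_Y[d],\qquad \bar\gamma\colon 0^*\cP_{\bs Y}\cong\omega_Y[-d].
\]
\item[(ii)] If $\bs Y$ is quasi-smooth, the class defined by $\gamma$ and $\bar\gamma$ satisfies
\[
e_\varphi(\bfT^*[-1]\bs Y)=[\bs Y]^{\vir}\in\HBM_{2d}(Y,\bZ).
\]
\item[(iii)] If $\bs Y$ is $-2$-shifted symplectic, every orientation determines an isomorphism $\delta\colon 0^!\varphi_q(\cP_{\bs Y})\cong\omega_Y$. The class $\sqrt{e_\varphi(\bfT^*[-1]\bs Y)}$ of the composition
\[
\bZ_Y[d]\xrightarrow{\gamma^{-1}}0^!\cP_{\bs Y}\longrightarrow 0^!\varphi_q(\cP_{\bs Y})\xrightarrow{\ \delta\ }\omega_Y
\]
satisfies
\[
\sqrt{e_\varphi(\bfT^*[-1]\bs Y)}=[\bs Y]^{\DT}\in\HBM_d(Y,\bZ).
\]
When $Y$ is a quasi-projective scheme, its image in $\HBM_d(Y,\bZ[\frac12])$ is the cycle class of the Oh--Thomas class. When $Y$ is a projective scheme, it is the integral Borisov--Joyce class.
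\end{itemize}
\end{thm}

The classes on the right are the cap products of the intrinsic normal cone with suitable Thom classes; see Definition~\ref{def:vir}. Parts (i) and (iii) prove both of Kinjo's conjectures. Over a connected $Y$, each of $\gamma$, $\bar\gamma$ and $\delta$ is unique up to sign. We fix their relative signs by asking that a certain cycle on the cone be effective. Kinjo instead defines $\bar\gamma$ by Verdier duality, and the sign in his theorem is the sign of that cycle \cite[Proposition 5.5]{Kin25}.

The conjectures concern only the restriction of $\varphi_q(\cP_{\bs Y})$ to the zero section. We deduce them from a description of the whole sheaf. The symplectic form identifies $\widetilde Y$ with its dual $t_0(\bfT[1]\bs Y)$, which contains the intrinsic normal cone $\fC_Y$.

\begin{thm}\label{thm:sheaf}
Let $\bs Y$ be an oriented $-2$-shifted symplectic derived Artin stack. There is a canonical isomorphism
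\[
\FS\bigl(\varphi_q(\cP_{\bs Y})\bigr)[-d]\cong\cP_{\bs Y},
\]
where $\FS$ is the Fourier--Sato transform. The support of $\varphi_q(\cP_{\bs Y})$ is $\fC_Y$. In each chart of \S\ref{ssec:charts}, this sheaf is Verdier's specialization of the constant sheaf to the normal cone.
\end{thm}

The proofs use the nondegeneracy of the symplectic form, but not its closedness.

\subsection{Strategy of the proof}

As in \cite{Kin25}, we factor the class through a top-dimensional cycle on $\fC_Y$, which can be computed locally. We write $\cP_{\bs Y}$ as the transform of a sheaf $\cS$ on $\fC_Y$, and construct maps $\bZ_{\fC_Y}\to\cS\to\omega_{\fC_Y}$ whose composition is $[\fC_Y]$.

Two further steps are needed. First, a quadratic complex has a Thom class even though the dimensions of its fibers jump. The reason is that the compactly supported cohomology of $\{\Re q\geq0\}$ does not jump (Proposition~\ref{prop:thom}). Second, $\varphi_q$ inverts the Fourier--Sato transform on sheaves supported in $\{q=0\}$ (Theorem~\ref{thm:phase}). We construct the comparison map from the Thom class, so it is defined globally, and we check locally that it is invertible.

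\subsection{Microlocal interpretation}

Theorem~\ref{thm:phase} is a stationary phase formula. If $\xi$ is isotropic for a symmetric form $b$ and $q(x)=b(x,x)$, then
\[
q(x)-2b(x,\xi)=q(x-\xi).
\]
So the two phases involved in $\varphi_q\circ\FS$ combine into a function with a single nondegenerate critical point, at $x=\xi$. The orientation plays the role of the square root of the Hessian determinant.

\subsection{Joyce's conjecture and related work}

Fourier transforms for perfect complexes are developed in \cite{KhaF,KK}. The announcement \cite{KK} by Khan and Kinjo treats quasi-smooth stacks by derived microlocalization. Khan, Kinjo, Park and Safronov have announced a proof of Joyce's conjecture on Lagrangian classes; see \cite[Introduction]{KKPS25} and the account in \cite[\S2.2]{Liu26}. Their work includes a general dimensional reduction theorem and a construction of DT4 classes from perverse pullbacks. We therefore claim no priority for parts (i) and (ii) of Theorem~\ref{thm:main}, or for the existence of DT4 classes on stacks. To our knowledge, the results about $\varphi_q(\cP_{\bs Y})$, namely Theorem~\ref{thm:main}(iii) and Theorem~\ref{thm:sheaf}, are new. None of the announced results is used below.

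The computation of the Fourier--Sato transform of a quadratic cone in a vector space is due to Kashiwara--Schapira \cite{KS97}. The description of DT4 classes by intersecting the normal cone with a real form is due to Oh--Thomas \cite{OT2}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} treats conic sheaves and Thom classes for perfect complexes. Section~\ref{sec:phase} proves the stationary phase formula. Section~\ref{sec:sp} constructs $\cS$ and the cone class. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:sheaf}. A gluing argument is postponed to Section~\ref{sec:post}.

\begin{NaC}\leavevmode
\begin{itemize}
\item Stacks are higher Artin stacks locally of finite type over $\bC$, and points are $\bC$-points. Derived stacks are locally of finite presentation. They are written in boldface, and their truncations in plain type.
\item $D(X)$ is the $\infty$-category of sheaves of complexes of abelian groups in the analytic topology, extended to stacks by descent. We use the six operations, with base change, the projection formula and smooth purity \cite{KS90,Kha25}. We put $\HBM_k(X)=H^{-k}(X,\omega_X)$. A sheaf on a closed substack is identified with its direct image.
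\item Suppose $A=f^{-1}(B)$, where $f\colon X\to\bA^k$ is a morphism and $B\subset\bC^k$ is locally closed. We put $\bZ_A=f^*\bZ_B$, $F_A=F\otimes\bZ_A$ and $\Gamma_AF=\sHom(\bZ_A,F)$.
\item As in \cite{Kin25}, $\varphi_f(F)=(\Gamma_{\{\Re f\leq0\}}F)_{\{f=0\}}$. The middle arrow of Theorem~\ref{thm:main}(iii) comes from the natural map $\Gamma_{\{f=0\}}F\to\varphi_f(F)$.
\item We often use that $R\Gamma_c$ of a half-open interval vanishes. By base change, $R\Gamma_c$ then vanishes for any space fibered in such intervals, with empty fibers allowed.
\item Statement numbers in \cite{Kin25} refer to the arXiv version.
\end{itemize}
\end{NaC}

\section{Preliminaries on sheaf operations}\label{sec:prelim}

\subsection{Conic sheaves}

Let $\bE$ be a perfect complex of rank $\rho$ on a stack $Y$, and let $\fE$ be the classical truncation of its total space. The projection and the zero section of any such stack, or of a cone inside it, are denoted by $\pi$ and $0$. For a point $y$ of $Y$ we put $H_y=H^0(\bE|_y)$ and $h^j(y)=\dim H^j(\bE|_y)$.

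A \emph{presentation} consists of a smooth map $X\to Y$ from an affine scheme and a bounded complex of vector bundles $(E^\bullet,\partial)$ representing $\bE|_X$. Put $K=\ker\partial^0$ and $\fE_X=\fE\times_YX$. We have maps
\[
E^0\xleftarrow{\ i\ }K\xrightarrow{\ a\ }\fE_X .
\]
Here $i$ is a closed immersion, and $a$ is a torsor under the total space of $E^{\leq-1}[-1]$. Thus $a$ is smooth and surjective of relative dimension $e=\sum_{j<0}(-1)^{j+1}\rank E^j$. Homotopy invariance and induction on the length of $E^{\leq-1}$ show that $a_!a^!\to\id$ and $\id\to a_*a^*$ are invertible, also after any base change. Hence
\[
\Phi\coloneqq i_*a^*\colon D(\fE_X)\to D(E^0)
\]
is fully faithful. For the same reason, sheaves on a fiber $\fE_y$ are the same as sheaves on $H_y$. The trace map identifies their compactly supported cohomology, up to an even shift.

We call $F\in D(\fE)$ \emph{conic} if, in every presentation, $\Phi F$ is bounded and its cohomology sheaves are locally constant along the $\bR^+$-orbits. The second condition can be tested on the spaces $H_y$.

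\begin{lem}\label{lem:contract}
For conic $F$, the natural maps $0^!F\to\pi_!F$ and $\pi_*F\to0^*F$ are isomorphisms. Moreover, $0_!$ is fully faithful on locally bounded complexes.
\end{lem}

\begin{proof}
The first assertion is local on $Y$. Since $a_!a^!\cong\id\cong a_*a^*$, it follows from the case of the vector bundle $E^0$, which is \cite[Proposition 3.7.5]{KS90}. If $M$ is locally bounded, then $0_!M$ is conic, and the composition $M\to0^!0_!M\to\pi_!0_!M=M$ is the identity. This proves the second assertion.
\end{proof}

\subsection{Fourier--Sato transforms}

Let $\fE^\vee$ be the stack attached to $\bE^\vee$, and let $p_1,p_2$ be the projections of $\fE\times_Y\fE^\vee$. Define
\[
\FS(F)=p_{2!}\bigl((p_1^*F)_{\{\Re\langle\ ,\ \rangle\leq0\}}\bigr).
\]
This functor commutes with arbitrary base change in $Y$. Base change and the projection formula give natural isomorphisms
\begin{equation}\label{eq:parseval}
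\FS(0_!\bZ_Y)\cong\bZ_{\fE^\vee},\qquad \pi_!(\FS(F)\otimes G)\cong\pi_!(F\otimes\FS(G))
\end{equation}
for $F\in D(\fE)$ and $G\in D(\fE^\vee)$. We write $K',a',e',\Phi'$ for the data attached to the dual of a presentation, so that $\rho=\rank E^0-e-e'$. We include a proof of the following form of Fourier inversion; compare \cite{KhaF,KK}.

\begin{lem}\label{lem:FS}
In a presentation, $\Phi'\FS(F)\cong\FS(\Phi F)[2e]$. The functor $\FS$ is an equivalence between the conic objects on $\fE$ and those on $\fE^\vee$. Locally on $Y$, its square is isomorphic to $(-1)^*[-2\rho]$.
\end{lem}

\begin{proof}
Over $K'$, the formula follows from base change and $a_!a^*[2e]\cong\id$. Let $\xi\in(E^0_y)^\vee$ lie outside $K'$. Then there is $w\in\im\partial^{-1}_y$ with $\Re\xi(w)\neq0$. The sheaf $\Phi F$ is constant along the real lines parallel to $w$, and $\{\Re\xi\leq0\}$ meets each of them in a closed half-line. So the stalk of $\FS(\Phi F)$ at $\xi$ vanishes, and the formula follows.

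For the bundle $E^0$, the square of $\FS$ on conic objects is $(-1)^*[-2\rank E^0]$ by \cite[Theorem 3.7.9]{KS90}. Since $\Phi$ and $\Phi'$ are fully faithful, the remaining assertions hold over every affine $X$ smooth over $Y$. The category of conic objects over $Y$ is the limit of the categories over these $X$, and $\FS$ commutes with the transition functors. Hence $\FS$ is an equivalence over $Y$.
\end{proof}

\subsection{Thom classes of quadratic complexes}

\begin{lem}\label{lem:real}
Let $V$ be a real vector space with a nondegenerate symmetric form $\beta$ of signature $(r,r)$. Write $\beta(x)=\beta(x,x)$ and $P=\{\beta\geq0\}$.
\begin{itemize}
\item[(i)] If $W\subset P$ is a linear subspace of dimension $r$, the restriction $R\Gamma_c(P)\to R\Gamma_c(W)\cong\bZ[-r]$ is invertible.
\item[(ii)] If $I\subset V$ is isotropic, $R\Gamma_c(P)\to R\Gamma_c(P\cap I^\perp)$ is invertible.
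\item[(iii)] Put $P_\xi=\{x\in P\mid\beta(x,\xi)\leq0\}$. If $\beta(\xi)\leq0$, then $R\Gamma_c(P)\to R\Gamma_c(P_\xi)$ is invertible. If $\beta(\xi)>0$, then $R\Gamma_c(P_\xi)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Choose an orthogonal decomposition $V=V_+\oplus V_-$ into definite subspaces. The projection $P\to V_+$ is proper, its fibers are closed balls, and it maps $W$ isomorphically onto $V_+$. This proves (i).

For (ii), write $I^\perp=I\oplus V'$, so that $P\cap I^\perp=I\times(P\cap V')$. By (i) for $V$ and for $V'$, both complexes restrict isomorphically to $R\Gamma_c(I\oplus V'_+)$.

We turn to (iii). If $\beta(\xi)>0$, choose $V_+$ containing $\xi$. Then $P_\xi$ is the preimage of a closed half-space of $V_+$. If $\beta(\xi)<0$, choose $V_-$ containing $\xi$. Then $P_\xi\to V_+$ is proper with nonempty convex fibers. If $\beta(\xi)=0$, then $\beta(x+t\xi)=\beta(x)+2t\beta(x,\xi)$, so $P\setminus P_\xi$ is fibered in closed half-lines parallel to $\xi$. The assertion follows in each case.
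\end{proof}

Let $(H,q)$ be a nondegenerate complex quadratic space of dimension $r$. An orientation of $H$ is an orientation of a positive definite real form $H_\bR$. By Lemma~\ref{lem:real}(i), this is the same as a generator of $H^r_c(\{\Re q\geq0\})$. For a complex isotropic subspace $I$, we match the orientations of $H$ and $I^\perp/I$ through the isomorphism
\begin{equation}\label{eq:reduction}
\Re\colon I\oplus(I^\perp/I)_\bR\to H_\bR ,
\end{equation}
where $I$ has its complex orientation. In particular, a maximal isotropic subspace of an even-dimensional $H$ determines an orientation. Two such subspaces determine the same one exactly when their intersection has even codimension in each.

A \emph{quadratic complex} is a perfect complex $\bE$ with a nondegenerate form $b\colon\Sym^2\bE\to\cO_Y$. We use $b$ to identify $\fE$ with $\fE^\vee$, and we put $q(x)=b(x,x)$ and
\[
P^\pm=\{\pm\Re q\geq0\},\qquad N=\{\Re q=0\},\qquad Q=\{q=0\}.
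\]
Every point is covered by a \emph{self-dual presentation}, in which $b$ is a symmetric isomorphism of complexes. To find one, take $E^\bullet$ minimal at the point, represent $b$ by a chain map, symmetrize, and shrink. Then $E^0$ is an orthogonal bundle, $I_y=\im\partial^{-1}_y$ is isotropic, $K_y=I_y^\perp$ and $H_y=I_y^\perp/I_y$.

An \emph{orientation} of $\bE$ is an isometric trivialization of its determinant. In a self-dual presentation it amounts to an orientation of $E^0$, and the resulting orientations of $E^0_y$ and $H_y$ match under \eqref{eq:reduction}. For three-term complexes this is the usual convention \cite{OT23,Par21}, and the general case is the same. Namely, one contracts $\det E^{>0}$ with $\det E^{<0}$ and multiplies by $c^{\rank E^{>0}}$ for a universal constant $c$. This operation is multiplicative in orthogonal sums. Over a point, $E^\bullet$ is the sum of its cohomology and of complexes $J\oplus J^\vee$, with $J=[\bC\xrightarrow{1}\bC]$ in degrees $j,j+1$ and $j\geq0$. The summands with $j>0$ contribute nothing, and those with $j=0$ determine $c$.

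\begin{prop}\label{prop:thom}
For a quadratic complex of rank $\rho$, the object $\pi_!\bZ_{P^+}[\rho]$ is a local system of rank one. Its trivializations are the orientations of $\bE$.
\end{prop}

\begin{proof}
The stalk at $y$ is the compactly supported cohomology of $\{\Re q\geq0\}\subset H_y$, up to a shift. So its generators are the orientations of $H_y$. In a self-dual presentation we have $\rho=r-2e$, where $r=\rank E^0$. Restriction to $K$ and the trace for $a$ give
\begin{equation}\label{eq:thomlocal}
(E^0\to X)_!\,\bZ_{\{\Re q\geq0\}}[r]\to(K\to X)_!\,\bZ_{\{\Re q\geq0\}}[r]\cong(\pi_!\bZ_{P^+})|_X[\rho].
\end{equation}
The source is the orientation sheaf of $E^0$. By Lemma~\ref{lem:real}(ii) the map is invertible, and on stalks it is the correspondence \eqref{eq:reduction}. Thus the pointwise bijection between generators and orientations is continuous.
\end{proof}

By Lemma~\ref{lem:contract}, an orientation therefore gives a \emph{Thom class}
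\[
\theta_+\colon0_!\bZ_Y\to\bZ_{P^+}[\rho]
\]
such that $\pi_!\theta_+$ is invertible. Multiplication by $\sqrt{-1}$ transports it to a class $\theta_-$ for $P^-$. The connected group $\bC^*$ acts on $Q$ over $Y$, hence acts trivially on $H^*(Y,\pi_!\bZ_Q)$. So $\theta_+$ and $\theta_-$ restrict to the same class
\[
\theta\colon0_!\bZ_Y\to\bZ_Q[\rho].
\]
Since $-1\in\bC^*$ multiplies $\theta_+$ by $(-1)^\rho$, we have $2\theta=0$ for odd $\rho$.

If instead $\bE$ has amplitude $\leq0$, then $\fE$ is a vector bundle stack. It has the usual Thom class $t\colon0_!\bZ_Y\to\bZ_\fE[2\rho]$, for which $\pi_!t$ is inverse to the trace. The next proposition says that both kinds of Thom class are Fourier dual to restriction maps.

\begin{prop}\label{prop:kernels}
For every perfect complex $\bE$ there is a canonical isomorphism $\FS(\bZ_{\fE^\vee})\cong0_!\bZ_Y[-2\rho]$. It is compatible with base change and has the following properties.
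\begin{itemize}
\item[(i)] If $\bE$ has amplitude $\leq0$, then $\FS$ sends the restriction $\bZ_{\fE^\vee}\to0_!\bZ_Y$ to $t[-2\rho]$.
\item[(ii)] If $\bE$ is an oriented quadratic complex, then $\theta_+$ induces an isomorphism $\FS(\bZ_{P^+})\cong\bZ_{P^-}[-\rho]$. The functor $\FS$ sends the restriction $\bZ_\fE\to\bZ_{P^+}$ to $\pm\theta_-[-2\rho]$, with a sign depending only on $\rho$.
\end{itemize}
\end{prop}

Together with \eqref{eq:parseval}, the first assertion gives natural isomorphisms
\begin{equation}\label{eq:FSzero}
\pi_!\FS(F)\cong0^*F[-2\rho],\qquad 0^*\FS(F)\cong\pi_!F .
\end{equation}

\begin{proof}
By \eqref{eq:parseval} and Lemma~\ref{lem:FS}, such an isomorphism exists locally. Lemma~\ref{lem:contract} then gives a canonical isomorphism $\FS(\bZ)\cong0_!\pi_!\FS(\bZ)$. Now $\pi_!\FS(\bZ)[2\rho]$ is the local system of Proposition~\ref{prop:thom} for $\bE\oplus\bE^\vee$ with the quadratic function $-\langle\ ,\ \rangle$. So we must orient this complex.

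At $y$, take $(-1)^{\sum_{j>0}h^j(y)}$ times the orientation determined by $H_y\subset H_y\oplus H_y^\vee$. In a presentation, $H_y$ corresponds to the maximal isotropic subspace $K_y\oplus\operatorname{Ann}(K_y)$ of $E^0_y\oplus(E_y^0)^\vee$. This subspace meets $E^0_y$ in codimension
\[
\rank\partial^0_y\equiv\sum_{j>0}\bigl(\rank E^j-h^j(y)\bigr)\pmod 2 .
\]
So our orientation is $(-1)^{\sum_{j>0}\rank E^j}$ times the one determined by $E^0$, and it is continuous. This proves the first assertion.

Property (i) can be checked on stalks after applying $\pi_!$. There the map is restriction to $H_y\subset H_y\oplus H_y^\vee$, and $h^j(y)=0$ for $j>0$. So (i) holds by the choice of orientation.

For (ii), consider the restriction map $\bZ_\fE[-\rho]\cong\pi^*\pi_!\bZ_{P^+}\to\FS(\bZ_{P^+})$. By Lemma~\ref{lem:real}(iii), it is invertible on $P^-$ and its target vanishes elsewhere. This gives the stated isomorphism. By \eqref{eq:FSzero}, the map $\FS(\bZ_\fE)\to\FS(\bZ_{P^+})$ becomes invertible after applying $\pi_!$. It is therefore $\theta_-[-2\rho]$ times a locally constant sign.

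This sign does not depend on the orientation, which enters twice. Its value at $y$ is computed from the quadratic space $H_y$ and the parity of $\sum_{j>0}h^j(y)$. That parity is the parity of $(h^0(y)-\rho)/2$. So the sign depends only on $\rho$ and $h^0(y)$. Finally, add to $\bE|_y$ the complex $J\oplus J^\vee$ on $\bA^1=\Spec\bC[z]$, where $J=[\cO\xrightarrow{z}\cO]$ lies in degrees $0,1$. Comparing $z=0$ with $z=1$ shows that the sign is unchanged when $h^0$ increases by two.
\end{proof}

\section{Vanishing cycles of the Fourier--Sato transform}\label{sec:phase}

In this section $\bE$ is an oriented quadratic complex of rank $\rho$. For $F$ supported on $Q$, we put
\[
\theta_F\coloneqq\pi_!(F\otimes\theta)[-\rho]\colon 0^*F[-\rho]\to\pi_!F .
\]

\begin{thm}\label{thm:phase}
Let $F$ be a conic constructible complex supported on $Q$, and put $G=\FS(F)[\rho]$.
\begin{itemize}
\item[(i)] There is a natural isomorphism $F\cong\varphi_q(G)$.
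\item[(ii)] There is a sign $\epsilon_\rho$, depending only on $\rho$, such that the composition
\[
0^*F[-\rho]\cong0^!G\to0^!\varphi_q(G)\cong0^!F\cong\pi_!F
\]
equals $\epsilon_\rho\theta_F$.
\end{itemize}
\end{thm}

\subsection{The comparison map}

Let $\mu\colon\fE\times_Y\fE\to\fE$ be given by $\mu(\xi,x)=x-\xi$, let $\Delta$ be the diagonal, and put
\[
T=\{(\xi,x)\mid q(\xi)=0,\ \Re b(\xi,x)\leq0,\ \Re q(x)\geq0\}.
\]
On $T$ we have $\Re q(x-\xi)=\Re q(x)-2\Re b(\xi,x)\geq0$, so $T\subset\mu^{-1}(P^+)$. Also $\Delta^{-1}(T)=Q$, and $\mu^*0_!\bZ_Y\cong\Delta_!\bZ_\fE$ by base change. Tensoring $\mu^*\theta_+$ with $\bZ_T$ thus gives a map of integral kernels
\begin{equation}\label{eq:kernel}
\Delta_!\bZ_Q\to\bZ_T[\rho].
\end{equation}
Applying $p_{2!}(p_1^*F\otimes-)$, we obtain
\[
\Theta\colon F\to G_{P^+}.
\]

The map $\Gamma_{P^-}G\to\Gamma_{P^-}(G_{P^+})=\Gamma_N(G_{P^+})$ has fiber $G_{\{\Re q<0\}}$. It therefore induces an isomorphism
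\begin{equation}\label{eq:twoforms}
(\Gamma_{P^-}G)_N\cong\Gamma_N(G_{P^+}).
\end{equation}
We will show that $\Gamma_N\Theta\colon F\to\Gamma_N(G_{P^+})$ is invertible. The left side of \eqref{eq:twoforms} is then supported on $Q$, so it equals $\varphi_q(G)$, and (i) follows.

\subsection{Proof of Theorem \ref{thm:phase}(i)}

\emph{Step 1: reduction to a trivial bundle.}
Take a self-dual presentation. By \eqref{eq:thomlocal}, $\theta_+$ is obtained by restricting the Thom class of $E^0$ to $K$ and applying $a_!$. The base change of $a$ along the subtraction map $\fE_X\times_XK\to\fE_X$ is $a\times\id\colon K\times_XK\to\fE_X\times_XK$. Hence, under Lemma~\ref{lem:FS}, $a^*\Theta$ is the restriction to $K$ of the map $\Theta$ for the bundle $E^0$ and the sheaf $\Phi F$. The source and target of the latter map are supported on $K$, and $\Phi$ commutes with $\Gamma_N$.

Localizing in the analytic topology, we may thus assume that $\fE=X\times V$, where $V$ is an oriented quadratic space of dimension $r$. Put $\beta=\Re b$. We now regard $Q$ and $P=P^+$ as subsets of $V$.

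The complex $\cC=\Cone(\Theta)$ is conic and $\bR$-constructible \cite[\S8.4]{KS90}. To prove $\Gamma_N\cC=0$, it suffices to show that the costalk of $\cC$ vanishes at every point $(y,x_0)$ with $\beta(x_0)=0$. By constructibility, this costalk is computed by the essentially constant pro-system $H_c^*(W\times B,\cC)$, where $W$ and $B$ run over the open neighborhoods of $y$ and $x_0$. We fix $W$ and show that the pro-system indexed by $B$ is zero.

For an open set $B\subset V$, integrating \eqref{eq:kernel} over $x\in B$ gives a map of sheaves on $V$,
\[
k_B\colon\bZ_{B\cap Q}\to\cK_B ,
\]
functorial in $B$. The sheaf $\cK_B$ is supported on $Q$. Its stalk at $\xi\in Q$ is $R\Gamma_c(A(B,\xi))[r]$, where
\[
A(B,\xi)=\{x\in B\mid\beta(x)\geq0,\ \beta(x,\xi)\leq0\}.
\]
By the projection formula,
\begin{equation}\label{eq:test}
R\Gamma_c(W\times B,\cC)\cong R\Gamma_c\bigl(W\times V,F\otimes\Cone(k_B)\bigr).
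\end{equation}
If $B$ is a small ball around $x_0$, then $\Omega=\bR^+B$ is an open convex cone, equal to $V$ if $x_0=0$. Each ray meets $\Omega\setminus B$ in a disjoint union of half-open intervals. So replacing $B$ by $\Omega$ changes neither $R\Gamma_c(W\times B,\cC)$ nor $\cK_B$.

\medskip
\emph{Step 2: $k_\Omega$ is invertible over $\Omega$.}
Let $\xi\in\Omega\cap Q$. The stalk of $k_\Omega$ at $\xi$ is the pullback of the Thom class under the map $A(\Omega,\xi)\to P$, $x\mapsto x-\xi$. We must show that it generates $R\Gamma_c(A(\Omega,\xi))$.

Consider first the open part of $A(\Omega,\xi)$ where $\beta(x,\xi)<0$, and slice it by the lines $x+t\xi$. Since $\xi$ lies in the open convex cone $\Omega$, such a line meets $\Omega$ in an interval $(t_0,\infty)$ with $t_0\geq-\infty$. The condition $\beta(x+t\xi)\geq0$ reads $t\leq t_1$. So every slice is half-open or empty, and this part has no compactly supported cohomology.

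The remaining part is $\Omega\cap P\cap\xi^\perp$, where $\perp$ refers to $\beta$. Translation by $-\xi$ preserves the cone $P\cap\xi^\perp$, and carries this part to a star-shaped open neighborhood of the vertex. Such a neighborhood has the same $R\Gamma_c$ as the whole cone. By Lemma~\ref{lem:real}(ii), the Thom class restricts to a generator of $R\Gamma_c(P\cap\xi^\perp)\cong\bZ[-r]$. This proves the claim. By \eqref{eq:test}, it also settles the case $x_0=0$.

\medskip
\emph{Step 3: the complement of $\Omega$.}
Suppose $x_0\neq0$. Fix $\Omega$ and put $R=V\setminus\Omega$. By Step 2, $\Cone(k_\Omega)$ is supported on the closed set $R$. So for an open set $B'\subset\Omega$, the map $\Cone(k_{B'})\to\Cone(k_\Omega)$ factors through $\Cone(k_{B'})_R=(\cK_{B'})_R$. It remains to show that the pro-system
\begin{equation}\label{eq:pro}
B'\longmapsto H^*_c(W\times R,F\otimes\cK_{B'}),
\end{equation}
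indexed by the neighborhoods $B'$ of $x_0$, is zero.

Let $w\in V$ satisfy $\beta(w,x_0)>0$, and put $R_w=\{\xi\mid\beta(w,\xi)\leq0\}$. The vector $w$ is transverse at $x_0$ to the hypersurface $\{\beta=0\}$. So $x_0$ has a basis of neighborhoods
\[
B'=\{n+tw\mid n\in N',\ |t|<\varepsilon\}\cong N'\times(-\varepsilon,\varepsilon),
\]
where $N'$ is open in this hypersurface and $B'\cap P=N'\times[0,\varepsilon)$. For $\xi\in R_w$, the function $\beta(n+tw,\xi)$ is nonincreasing in $t$. Hence every fiber of $A(B',\xi)\to N'$ is empty or of the form $[t_1,\varepsilon)$. Thus $\cK_{B'}$ vanishes on $R_w$ for a cofinal family of $B'$.

If $\xi\notin\bR_{\geq0}x_0$, there is a vector $w$ with $\beta(w,x_0)>0>\beta(w,\xi)$. By compactness of the unit sphere, finitely many half-spaces $R_w$ cover $R$. So $R$ has a finite filtration by closed subsets in which each successive difference lies in one $R_w$. The analogue of \eqref{eq:pro} for each difference is pro-zero. Pro-zero systems are stable under subobjects, quotients and extensions, so \eqref{eq:pro} is pro-zero. \qed

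\subsection{Proof of Theorem \ref{thm:phase}(ii)}

By \eqref{eq:twoforms} and Lemma~\ref{lem:contract}, the maps $0^!G\to0^!\varphi_q(G)\xleftarrow{\sim}0^!F$ are identified with
\[
\pi_!G\longrightarrow\pi_!(G_{P^+})\xleftarrow{\ \pi_!\Theta\ }\pi_!F .
\]
By \eqref{eq:parseval}, this diagram is obtained by applying $\pi_!(F\otimes-)$ to
\[
\FS(\bZ_\fE)[\rho]\longrightarrow\FS(\bZ_{P^+})_Q[\rho]\xleftarrow{\ k\ }\bZ_Q ,
\]
where $k$ is the image of \eqref{eq:kernel} under $p_{1!}$. Proposition~\ref{prop:kernels}(ii) identifies the middle term with $\bZ_Q$. It identifies the left arrow with $\theta[-\rho]$, up to a sign depending only on $\rho$. The map $k$ becomes a locally constant integer on $Q$. Along the zero section, both $k$ and the identification of the middle term are $\pi_!\theta_+$. As the fibers of $Q\to Y$ are connected, $k=1$. \qed

\section{The specialization sheaf and the cone class}\label{sec:sp}

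In this section $\bs Y$ is an arbitrary derived Artin stack of virtual dimension $d$. We apply Section~\ref{sec:prelim} to $\bE=\bT_{\bs Y}[1]|_Y$, which has rank $\rho=-d$, and we write $\fN$ for $\fE$. Then $\fN^\vee=\widetilde Y$.

\subsection{Charts}\label{ssec:charts}

A \emph{chart} of $\bs Y$ is a diagram
\[
c=(\bs Y\xleftarrow{\ f\ }\bs X\xrightarrow{\ j\ }\bs Z)
\]
in which $\bs X$ and $\bs Z$ are affine, $f$ is smooth, $\bs Z$ is quasi-smooth, $j$ is an isomorphism on truncations, and $\bL_j$ lies in degrees $\leq-2$. Charts cover $\bs Y$. Indeed, $\bs X$ is locally the spectrum of a standard form cdga \cite[Theorem 4.1]{BBJ19}, and its subalgebra generated in degrees $0$ and $-1$ defines $\bs Z$.

After shrinking, $\bs Z$ is the derived zero locus of a section $s$ of a trivial bundle $E$ of rank $r$ on a smooth scheme $U$ of dimension $n$, with $\Omega_U$ trivial. The cotangent triangles of $f$ and $j$ give a presentation
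\begin{equation}\label{eq:pres}
\bE|_X\simeq[\cdots\to E^{-2}\to T_U|_X\xrightarrow{ds}E|_X\to E^1\to\cdots]
\end{equation}
with $E^0=E|_X$ and $e=n-\dim f$. Its scheme $K'$ is $\widetilde Z=\Crit(\bar s)$, where $\bar s\colon E^\vee\to\bA^1$ is pairing with $s$. The resulting smooth map
\[
g\colon\widetilde Z\to\widetilde X\cong\widetilde Y\times_YX\to\widetilde Y
\]
depends only on $c$, and has relative dimension $e'+\dim f$.

The intrinsic normal cone $\fC=\fC_Y$ is a closed substack of $\fN$ of pure dimension zero \cite{BF97,AP19}. Its preimage in $K$ is the normal cone $C=C_{X/U}\subset E|_X$, and $C\to\fC$ is smooth of relative dimension $n$. Since $\omega_\fC$ lies in degrees $\geq0$, classes in $\HBM_0(\fC)$ form a sheaf. In particular, the cycles $[C]$ define a class $[\fC]\in\HBM_0(\fC)$.

We use the following facts about $\cP_{\bs Y}$. For (a) and (b), see \cite{Joy15,BBDJS15,BBBBJ15}, and see \cite{KKPS25} for higher stacks and integer coefficients.
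\begin{itemize}
\item[(a)] A d-critical stack $S$ has a canonical line bundle $K_S$ on $S_{\mathrm{red}}$, with fibers $\det(\tau^{\geq0}(\bL_S|_x))^{\otimes2}$. A square root $M$ of $K_S$ determines a perverse sheaf $\varphi_S$. A smooth map $g\colon S'\to S$ pulls back the d-critical structure. There is an isomorphism $K_{S'}\cong g^*K_S\otimes(\det\bL_g)^{\otimes2}$, given on fibers by the cotangent triangle. For the square root $g^*M\otimes\det\bL_g$ we have $\varphi_{S'}\cong g^*\varphi_S[\dim g]$, functorially in $g$ and $M$.
\item[(b)] The d-critical structure of $\widetilde Y$ is the restriction of the Liouville form. The bundle $K_{\widetilde Y}$ is identified with $\det\bL_{\bfT^*[-1]\bs Y}$, on fibers by means of the symplectic pairing. The sheaf $\cP_{\bs Y}$ is attached to the square root $\pi^*\det\bL_{\bs Y}$ given by the cotangent triangle of the projection.
\item[(c)] For $\bs Z$ as above, $\cP_{\bs Z}\cong\varphi_{\bar s}(\bZ_{E^\vee})[n+r]$. This is the statement that the torsor of orientations is trivial \cite[Lemma 2.19]{Kin22}, so it holds for any coefficients.
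\end{itemize}
Conventions for the identifications in (a) and (b) differ by constants depending on ranks. The next proof does not depend on these constants.

\begin{lem}\label{lem:chart}
A chart $c$ determines an isomorphism $\eta_c\colon g^*\cP_{\bs Y}[\dim g]\cong\cP_{\bs Z}$. It is compatible with equivalences and \'etale base changes of charts.
\end{lem}

\begin{proof}
For any morphism $\bs A\to\bs B$, the Liouville forms of $\bfT^*[-1]\bs A$ and $\bfT^*[-1]\bs B$ have the same pullback to $\bs A\times_{\bs B}\bfT^*[-1]\bs B$. Applying this to $f$ and $j$ shows that $g$ preserves the d-critical structures.

We have $\det\bL_g\cong\pi^*(\det\bL_f\otimes\det\bL_j^\vee)$. So the cotangent triangles of $f$ and $j$ give an isomorphism
\[
\kappa\colon g^*\pi^*\det\bL_{\bs Y}\otimes\det\bL_g\cong\pi^*\det\bL_{\bs Z}.
\]
Both sides are square roots of $K_{\widetilde Z}$, so $\kappa^{\otimes2}$ is an invertible function $\lambda$ on $\widetilde Z_{\mathrm{red}}$. It is constant on the fibers of $\widetilde Z\to X$, which are affine spaces. By (a) and (b), its value at the zero vector over $x$ depends only on the isomorphism class of the diagram of complexes of vector spaces
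\[
\bL_{\bs Y}|_{f(x)}\to\bL_{\bs X}|_x\leftarrow\bL_{\bs Z}|_x .
\]
There are only countably many such classes. A regular function with countably many values on a reduced scheme of finite type is locally constant, so $\lambda$ is locally constant. Let $\sqrt\lambda$ be its square root with argument in $[0,\pi)$. Then $\kappa/\sqrt\lambda$ is an isomorphism of square roots, and (a) gives $\eta_c$. Each step has the stated compatibility.
\end{proof}

\subsection{The local model}

Let $M\subset E\times\bA^1$ be the closure of $\{(s(z)/\tau,\tau)\mid z\in U,\ \tau\neq0\}$. Its fiber over $\tau=0$ is $C$ \cite[Remark 5.1.1]{Ful84}. Consider the inclusions
\[
C\xrightarrow{\ \iota\ }\tau^{-1}(\bR_{\geq0})\xleftarrow{\ \jmath\ }M_+\coloneqq\tau^{-1}(\bR_{>0})\cong U\times\bR_{>0},
\]
and put $\Psi=\iota^*\jmath_*\bZ$. Nearby cycles of constructible complexes may be computed along a ray \cite[\S1.1]{Sch03}. So $\Psi$ is Verdier's specialization of $\bZ_U$ \cite{Ver81}; in particular it is conic and constructible.

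The next proposition is the integral version, for the constant sheaf, of \cite[Theorems 3.3 and 4.1]{Kin25}. The proof of (i) follows Kinjo's argument.

\begin{prop}\label{prop:local}\leavevmode
\begin{itemize}
\item[(i)] $\FS(\Psi)\cong\varphi_{\bar s}(\bZ_{E^\vee})$ on $E^\vee|_X$.
\item[(ii)] There are maps $\bZ_C\xrightarrow{u_0}\Psi\xrightarrow{v_0}\omega_C[-2n]$ such that $0^*u_0$ and $0^!v_0$ are invertible and $v_0u_0=[C]$.
\end{itemize}
\end{prop}

\begin{proof}
We begin with (ii). Let $u_0$ be induced by $\bZ\to\jmath_*\bZ$. The stalk of $\Psi$ at the zero vector over $x$ is the colimit of the cohomology of the sets
\[
\{(z,\tau)\mid z\in B,\ |s(z)|<\varepsilon\tau,\ 0<\tau<\varepsilon\},
\]
where $B$ is a neighborhood of $x$ in $U$. Such a set is fibered in open intervals over $\{z\in B\mid|s(z)|<\varepsilon^2\}$. The latter sets form a basis of neighborhoods of $x$, so $0^*u_0$ is invertible.

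The Verdier dual of $\Psi$ is $\iota^!\jmath_!\bZ[2n+1]\cong\Psi[2n]$. Let $v_0$ be the dual of $u_0$. Then $0^!v_0$ is invertible. Up to a universal sign, $v_0u_0$ is the boundary of $[M_+]\in\HBM_{2n+1}(M_+)$. This boundary can be computed on the normalization of $M$, near general points of the special fiber. There $\tau=z_1^k$ in local coordinates, and $M_+$ consists of $k$ sheets with the same boundary. Hence the boundary is the divisor of $\tau$, which is $[C]$. Adjusting the sign of $v_0$ proves (ii).

For (i), consider the map of real vector bundles $m\colon U\times\bR\to E$, $m(z,t)=ts(z)$. Its transpose is $\Re\bar s$. The transform of $\bZ_{\bR_{\geq0}}$ is $\bZ_{\bR_{>0}}=\Gamma_{\bR_{\geq0}}\bZ_\bR$. So \cite[Proposition 3.7.14]{KS90} gives
\[
\FS(m_*\bZ_{U\times\bR_{\geq0}})\cong\Gamma_{\{\Re\bar s\geq0\}}\bZ_{E^\vee}.
\]
Over $X$ the right side is $\varphi_{-\bar s}(\bZ)$, which half of the monodromy identifies with $\varphi_{\bar s}(\bZ)$.

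Putting $\tau=1/t$ identifies $m_*\bZ_{U\times\bR_{\geq0}}$ with the direct image of $\bZ$ under $M_+\to E$. Base change therefore gives a map $(m_*\bZ_{U\times\bR_{\geq0}})|_{E|_X}\to\Psi$, and it remains to see that it is invertible. On the zero section both sides are $\bZ_X$, compatibly with their unit maps; for the source this follows from \cite[Proposition 3.7.5]{KS90}. Let $p\in E|_X$ be nonzero. If $s(z)/\tau$ tends to $p$, then $s(z)$ tends to $0$, and hence so does $\tau$. The neighborhoods of $p$ in $E$ and of $(p,0)$ in $E\times\bA^1$ thus cut out cofinal families of subsets of $M_+$. So the two stalks at $p$ agree.
\end{proof}

\subsection{The cone class}

By Lemma~\ref{lem:chart}, fact (c) and Proposition~\ref{prop:local}, in each chart we have
\[
\Phi'\cP_{\bs Y}\cong\FS(\Psi)[n+r-e'-\dim f]=\FS(\Psi)[2e+\rho].
\]
In particular $\cP_{\bs Y}$ is conic. By Lemma~\ref{lem:FS}, there is an essentially unique conic complex $\cS$ on $\fN$ with an isomorphism
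\begin{equation}\label{eq:S}
\FS(\cS)[-d]\cong\cP_{\bs Y},
\end{equation}
and $\Phi\cS\cong\Psi$ in each chart. Hence $\cS$ is constructible and supported on $\fC$. Its support is all of $\fC$, because $v_0u_0=[C]$. Moreover, $L\coloneqq0^*\cS$ is a local system of rank one on $Y$.

\begin{prop}\label{prop:trivial}
The local system $L$ is trivial. Trivializations can be chosen for all $\bs Y$ compatibly with \'etale pullback.
\end{prop}

The proof is given in Section~\ref{sec:post}. Since $\pi_*\cS\cong L$, the trivialization is a map $u\colon\bZ_\fC\to\cS$ such that $0^*u$ is invertible.

\begin{prop}\label{prop:cone}
There is a unique map $v\colon\cS\to\omega_\fC$ such that $0^!v$ is invertible and $vu=[\fC]$.
\end{prop}

\begin{proof}
Over a chart, $u$ agrees with $u_0$ up to a locally constant sign. Since $\Phi$ is fully faithful, $\pm v_0$ gives a solution over that chart. In particular, $\pi_!\cS\cong0^!\cS$ is locally isomorphic to $\omega_Y$. Therefore
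\[
\pi_*\sHom(\cS,\omega_\fC)\cong\sHom(\pi_!\cS,\omega_Y)
\]
is a local system of rank one. Its generators are the maps $v$ for which $0^!v$ is invertible. Of the two local generators, exactly one makes $vu$ an effective cycle. So the local solutions glue uniquely. The equality $vu=[\fC]$ holds globally, since it can be checked locally.
\end{proof}

Replacing $u$ by $-u$ replaces $v$ by $-v$. The classes constructed below therefore do not depend on the trivialization of $L$.

\section{Virtual classes via vanishing cycles}\label{sec:main}

\subsection{Virtual classes}

If $\bs Y$ is quasi-smooth, then $\bE$ has amplitude $\leq0$. If $\bs Y$ is $-2$-shifted symplectic, then $\bE$ is a quadratic complex, and an orientation of $\bs Y$ is an orientation of $\bE$. In this case $\fN\cong\widetilde Y$, and $q$ is the function of the introduction.

For schemes, the following lemma is contained in \cite[\S4]{OT23}. Our proof is a variant of cone reduction \cite{KL13}.

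\begin{lem}\label{lem:isotropic}
The function $q$ vanishes at every point of $\fC$.
\end{lem}

\begin{proof}
Work in a chart. By \eqref{eq:pres}, the pullback of $q$ to $C$ is homogeneous of degree two and invariant under translation by $ds(T_U)$. Given $p\in C$, choose a smooth curve germ mapping to $M$ through $p$, on which $\tau$ is not identically zero. Write it as $(z,w,\tau)$, where $s(z)=\tau w$. Let $A$ be the quotient of the local ring of the curve by $\tau$. Then $(z,w)$ is an $A$-point of $C$.

Differentiating along the curve gives $ds(z')=\tau'w$ over $A$. Invariance yields $(1+\lambda\tau')^2q(w)=q(w)$ for all $\lambda\in\bC$, so $\tau'q(w)=0$ in $A$. In characteristic zero, $\tau'\neq0$ in $A$. Hence $q(w)$ is not a unit, and $q(p)=0$.
\end{proof}

\begin{dfn}\label{def:vir}
Regard $[\fC]$ as a map $\pi_!\bZ_\fC\to\omega_Y$. For quasi-smooth $\bs Y$, and for oriented $-2$-shifted symplectic $\bs Y$, respectively, we restrict the Thom class to $\fC$ and put
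\begin{align*}
[\bs Y]^{\vir}&\colon\ \bZ_Y[2d]\xrightarrow{\ t\ }\pi_!\bZ_\fC\xrightarrow{[\fC]}\omega_Y,\\
[\bs Y]^{\DT}&\colon\ \bZ_Y[d]\xrightarrow{\ \theta\ }\pi_!\bZ_\fC\xrightarrow{[\fC]}\omega_Y .
\end{align*}
\end{dfn}

The first class is the Gysin pullback of $[\fC]$ along the zero section of $\fN$. It is thus the usual virtual fundamental class in Borel--Moore homology \cite{BF97,AP19}. The second is compared with the known classes in \S\ref{ssec:compare}.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:sheaf}]
By Lemma~\ref{lem:isotropic}, $\cS$ is supported on $Q$. Theorem~\ref{thm:phase}(i) and \eqref{eq:S} give
\begin{equation}\label{eq:main}
\varphi_q(\cP_{\bs Y})\cong\cS .
\end{equation}
All the assertions now follow from the properties of $\cS$ listed after \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Using Lemma~\ref{lem:contract}, \eqref{eq:FSzero} and \eqref{eq:S}, define
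\begin{align*}
\gamma&\colon\ 0^!\cP_{\bs Y}\cong0^*\cS[d]\xrightarrow{(0^*u)^{-1}}\bZ_Y[d],\\
\bar\gamma&\colon\ 0^*\cP_{\bs Y}\cong0^!\cS[-d]\xrightarrow{\ 0^!v\ }\omega_Y[-d].
\end{align*}

(ii) Here $\pi\colon\widetilde Y\to Y$ is affine, and the zero section is a closed immersion. The map $\pi_!\cP_{\bs Y}\to\pi_*\cP_{\bs Y}\cong0^*\cP_{\bs Y}$ is obtained by applying $\pi_!(\cP_{\bs Y}\otimes-)$ to the restriction $\bZ_{\widetilde Y}\to0_!\bZ_Y$. By \eqref{eq:parseval} and Proposition~\ref{prop:kernels}(i), it is a shift of $\pi_!(\cS\otimes t)$. So $e_\varphi(\bfT^*[-1]\bs Y)$ is the composition
\[
\bZ_Y[2d]\xrightarrow{0^*u}0^*\cS[2d]\xrightarrow{\pi_!(\cS\otimes t)}\pi_!\cS\xrightarrow{\ v\ }\omega_Y .
\]
The middle arrow is natural in $\cS$. The composition therefore equals $t\colon\bZ_Y[2d]\to\pi_!\bZ_\fC$ followed by $vu=[\fC]$. This is $[\bs Y]^{\vir}$.

(iii) Define
\[
\delta\colon\ 0^!\varphi_q(\cP_{\bs Y})\overset{\eqref{eq:main}}{\cong}0^!\cS\xrightarrow{\ \epsilon_{-d}\,0^!v\ }\omega_Y .
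\]
By Theorem~\ref{thm:phase}(ii), the class $\sqrt{e_\varphi(\bfT^*[-1]\bs Y)}$ is the composition
\[
\bZ_Y[d]\xrightarrow{0^*u}0^*\cS[d]\xrightarrow{\ \theta_\cS\ }\pi_!\cS\xrightarrow{\ v\ }\omega_Y .
\]
Naturality of $\theta_F$ gives $\theta_\cS\circ0^*u=\pi_!u\circ\theta_{\bZ_\fC}$. Since $vu=[\fC]$, the composition is $[\bs Y]^{\DT}$. The two comparisons are Proposition~\ref{prop:compare} below.

All the constructions commute with \'etale pullback, by Proposition~\ref{prop:trivial} and the uniqueness in Proposition~\ref{prop:cone}.
\end{proof}

\subsection{The Oh--Thomas and Borisov--Joyce classes}\label{ssec:compare}

\begin{prop}\label{prop:compare}
Let $\bs Y$ be an oriented $-2$-shifted symplectic derived scheme. If $Y$ is quasi-projective, the image of $[\bs Y]^{\DT}$ in $\HBM_d(Y,\bZ[\frac12])$ is the cycle class of the Oh--Thomas class. If $Y$ is projective, $[\bs Y]^{\DT}$ is the Borisov--Joyce class in $H_d(Y,\bZ)$.
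\end{prop}

\begin{proof}
By \cite[\S4]{OT23}, $\bE$ has a global self-dual resolution $[T\to E\to T^\vee]$, and the preimage $C\subset E$ of $\fC$ is an isotropic cone. Let $\sigma$ be the tautological section of $E$ over $C$. The isomorphism \eqref{eq:thomlocal} is now defined over all of $Y$. It identifies $\theta|_\fC$ with the pullback of the Thom class of a real form $E_\bR$ under $\Re\colon C\to E_\bR$. Therefore
\begin{equation}\label{eq:realform}
[\bs Y]^{\DT}=\mathrm e(E_\bR,\Re\sigma)\cap[C],
\end{equation}
where $\mathrm e(-,-)$ is the localized Euler class. The right side is the intersection of $C$ with $\sqrt{-1}E_\bR$ in $E$. For projective $Y$, Oh and Thomas prove that this intersection is the integral Borisov--Joyce class; see the formulas preceding \cite[Theorem 4]{OT2}.

We now invert $2$. If $d$ is odd, the Oh--Thomas class is zero by definition, and $[\bs Y]^{\DT}$ vanishes because $2\theta=0$. If $d$ is even, the Oh--Thomas class is $\sqrt{\mathrm e}(E,\sigma)[C]$. We use the following properties of the localized square root Euler class, for an isotropic section $\sigma$ over a variety $W$ \cite[\S3]{OT23}, \cite{KP20}.
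\begin{itemize}
\item It commutes with proper pushforward.
\item If $\sigma=0$, it is the Edidin--Graham class $\sqrt{\mathrm e}(E)$. This class acts on homology as $\mathrm e(E_\bR)$ \cite{EG95}.
\item If $\sigma$ vanishes exactly along a Cartier divisor $D$, it defines an isotropic subbundle $I=\cO(D)\subset E$, and $\sqrt{\mathrm e}(E,\sigma)[W]=\sqrt{\mathrm e}(I^\perp/I)\cap[D]$.
\end{itemize}
Cap product with $\mathrm e(E_\bR,\Re\sigma)$ also commutes with proper pushforward, and it does not depend on the real form. Each component of $C$ either lies in the zero section or has a blowup on which $\sigma$ vanishes along a Cartier divisor. So it suffices to compare the two classes in the last two cases.

The case $\sigma=0$ is immediate. In the divisor case, choose a continuous orthogonal splitting $E=(I\oplus I^\vee)\oplus I^\perp/I$. It gives an oriented isomorphism $E_\bR\cong I\oplus(I^\perp/I)_\bR$, under which $\Re\sigma$ is the canonical section of $\cO(D)$. Hence
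\[
\mathrm e(E_\bR,\Re\sigma)\cap[W]=\mathrm e\bigl((I^\perp/I)_\bR\bigr)\cap[D],
\]
as required.
\end{proof}

\section{Postponed proofs}\label{sec:post}

It remains to prove Proposition~\ref{prop:trivial}. We avoid computing signs by using only charts with the same numerical invariants. Say that a chart has \emph{level $k$} if $\vdim\bs X=k$ and $\vdim\bs Z=0$.

Two operations produce new charts from a given one. Multiplying both $\bs X$ and $\bs Z$ by $\bA^1$ raises both virtual dimensions by one. Adjoining to $\cO(\bs Z)$ a free closed generator of degree $-1$, sent to zero in $\cO(\bs X)$, lowers $\vdim\bs Z$ by one. Hence the open substacks $Y_k\subset Y$ covered by the charts of level $k$ increase with $k$ and exhaust $Y$.

\begin{lem}\label{lem:unique}
Let $c$ and $c'$ be charts of level $k$, and let $\alpha$ be a point of $X\times_YX'$ lying over $(x,x')$. Then $c$ and $c'$ become equivalent on \'etale neighborhoods of $x$ and $x'$, by an equivalence which induces $\alpha$.
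\end{lem}

\begin{proof}
We first arrange that $\bs X=\bs X'$ over $\bs Y$. Write $T_x=H^0(\bT_{\bs X}|_x)$, and similarly at other points, and put $y=f(x)$. A smooth map is surjective on $H^0$ of the tangent complex and bijective on $H^i$ for $i>0$. Since the levels agree, $\dim T_x=\dim T_{x'}$. So we can choose an isomorphism $T_x\cong T_{x'}$ over $T_y$.

Take an affine $\bs W$ smooth over $\bs X\times_{\bs Y}\bs X'$, with a point $w$ over $\alpha$. The map $T_w\to T_x\times_{T_y}T_{x'}$ is surjective, so the graph of our isomorphism lifts isomorphically to a subspace $T\subset T_w$. Choose functions on $\bs W$ which vanish at $w$ and whose differentials form a basis of the annihilator of $T$. Their derived zero locus maps to $\bs X$ and to $\bs X'$, inducing isomorphisms of tangent complexes at $w$. It is therefore \'etale over both near $w$. An \'etale map to $X$ lifts uniquely to $\bs Z$, and likewise for $\bs Z'$. So we may assume that $\bs X=\bs X'=\Spec A$.

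We now compare $\bs Z=\Spec B$ with $\bs Z'$, localizing around $x$ whenever necessary. We use the Hurewicz theorem for the cotangent complex \cite[\S7.4.3]{Lur}: if a map of connective cdgas is bijective on $H^0$, then $H^{-1}$ of its cotangent complex is its cokernel on $H^{-1}$. In particular, $B\to A$ is surjective on $H^{-1}$.

Take a standard form model of $A$ which is minimal at $x$ \cite[Theorem 4.1]{BBJ19}, and let $B_0\to A$ be the subalgebra generated in degrees $0$ and $-1$. This map is bijective on $H^0$ and surjective on $H^{-1}$. By minimality, $H^{-1}(\bL_{B_0}|_x)\cong H^{-1}(\bL_A|_x)$. Locally, $B_0$ is equivalent to a semi-free cdga on finitely many generators of degrees $0$ and $-1$. The fiber of $B\to A$ lies in degrees $\leq-1$, so $B_0\to A$ lifts, one generator at a time, to a map $B_0\to B$.

This lift is bijective on $H^0$, and $H^{-1}(\bL_{B_0}|_x)\to H^{-1}(\bL_B|_x)$ is injective. Hence $\bL_{B/B_0}\cong B^{\oplus l}[1]$ near $x$, where $l=\vdim\Spec B_0$. Lift a basis of $H^{-1}(\bL_{B/B_0})$ to classes $\zeta_1,\dots,\zeta_l\in H^{-1}(B)$. After subtracting classes from $H^{-1}(B_0)$, we may assume that they vanish in $H^{-1}(A)$. The map $B_0[\zeta_1,\dots,\zeta_l]\to B$ is bijective on $H^0$ and has zero cotangent complex, so it is an equivalence.

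Thus $B\to A$ is equivalent to the map $B_0[\zeta_1,\dots,\zeta_l]\to A$ which sends each $\zeta_i$ to zero. The same holds for $\bs Z'$, with the same $l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
By \eqref{eq:FSzero}, $L[d]\cong\pi_!\cP_{\bs Y}$. For a chart $c$, the isomorphism $\eta_c$ and the trace for $a'$ give
\[
L|_X\cong\pi_!\cP_{\bs Z}[-\vdim\bs Z].
\]
By \cite[Theorem 3.1]{Kin22}, the right side has a natural trivialization after tensoring with $\bQ$. On each local model $(U,E,s)$ it is Davison's isomorphism, so it commutes with \'etale base change. Let $\ell_c$ be the generator of $L|_X$ which is a positive multiple of this rational generator. By Lemma~\ref{lem:chart}, $\ell_c$ is compatible with equivalences and \'etale base changes of charts.

If $c$ and $c'$ both have level $k$, Lemma~\ref{lem:unique} shows that $\ell_c$ and $\ell_{c'}$ agree at every point of $X\times_YX'$. They therefore descend to a generator $\ell_k$ of $L|_{Y_k}$. A chart of a stack \'etale over $\bs Y$ is also a chart of $\bs Y$, so $\ell_k$ commutes with \'etale pullback.

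It remains to make one choice of signs for all $k$. Fix a nonprincipal ultrafilter on the positive integers; it serves only as a sign convention. At each point $y$, the generator $\ell_k(y)$ is defined for all large $k$ and takes one of two values. Let $\ell(y)$ be its limit along the ultrafilter. On a connected quasi-compact open substack, the $\ell_k$ differ from each other by constant signs, so $\ell$ agrees there with one of them. Hence $\ell$ is a global generator of $L$, and it commutes with \'etale pullback.
\end{proof}

\end{document}
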